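\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{note}[theorem]{Note}
\numberwithin{equation}{section}
\def\CC{\mathbb{C}}
\def\RR{\mathbb{R}}
\def\phi{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Analytic obstruction to integrability of billiards\\ in algebraic ovals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It is proved that the billiard in a positively curved oval of a nonsingular algebraic curve of degree at least three has, for each winding number, only finitely many caustics made of periodic orbits. The same holds for curves with singular branches of all but two kinds, and in particular for noncircular tables whose support function is a trigonometric polynomial.

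Birkhoff's conjecture follows for these tables, with no assumption of symmetry or of closeness to an ellipse. The obstruction is quantitative: the extreme lengths of the orbits with $q$ reflections and a given winding number differ by at least $e^{-Cq}$.

The orbits are continued to the complex domain, up to the nearest singularity. There the billiard reduces to a first order difference equation whose local conserved quantity is shown not to be single valued.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

The billiard in an ellipse is integrable, and for every $q\ge3$ it has a caustic all of whose tangent trajectories close after $q$ reflections. Birkhoff's conjecture asserts that no other convex table is integrable near its boundary. A stronger form of the question asks whether a sequence of such caustics already forces the table to be an ellipse (see \S\ref{hist}).

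The difficulty is that every smooth table of positive curvature is integrable near its boundary to all orders of perturbation theory. For an analytic table the obstruction at period $q$ is exponentially small in $q$, and no finite computation with asymptotic series can detect it.

Costin and Kruskal \cite{CK} test a recurrence for integrability by extending its solutions and its local conserved quantities to the complex domain. The conserved quantity, obtained at a parabolic fixed point by Borel summation, is continued by means of its functional equation, and the singularities it meets are the obstruction. They apply this to first order equations such as the logistic map. Here we use the idea for billiards. Near a complex inflection point or cusp of the boundary, the billiard reduces to a first order equation whose conserved quantity can be continued until it meets a corner or a cusp (Theorem~\ref{T3}). The resulting obstruction can be carried back to the real table (Theorem~\ref{T1}), and it singles out the ellipses in a large class of algebraic ovals (Theorem~\ref{T2}).

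\subsection{Setting}

An \emph{oval} is a closed, convex, real analytic curve $\gamma\subset\RR^2$ of positive curvature. A \emph{$(p,q)$-orbit} is a closed billiard trajectory with $q$ reflections such that the counterclockwise arcs from each point of reflection to the next cover $\gamma$ exactly $p$ times. We write
\[
\Delta(p,q)=\text{(greatest length of a $(p,q)$-orbit)}-\text{(least length of a $(p,q)$-orbit)}.
\]
A caustic is \emph{$(p,q)$-resonant} if its tangent trajectories, run counterclockwise, are all $(p,q)$-orbits.

We assume that $\gamma$ lies on an irreducible algebraic curve $\Gamma\subset\CC\mathbb P^2$. A local branch of $\Gamma$ has a multiplicity $\mu\ge1$ and an intersection number $\nu>\mu$ with its tangent. It is \emph{ordinary} if $(\mu,\nu)=(1,2)$ and \emph{singular} if $\mu\ge2$. The line at infinity is denoted by $\ell_\infty$. The \emph{cyclic points} are $[1:\pm i:0]$, and an affine line through one of them is \emph{isotropic}.

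\begin{definition}\label{adm}
The oval $\gamma$ is \emph{admissible} if $\Gamma$ has no singular branch of either of the following kinds:

(a) $\nu=2\mu$, and the tangent is not $\ell_\infty$;

(b) $\nu\le2\mu$, and the branch is tangent to $\ell_\infty$ at a noncyclic point.
\end{definition}

In particular, all ovals of nonsingular curves and of nodal curves are admissible.

\subsection{A lower bound for the splitting of lengths}

\begin{theorem}\label{T1}
Let $\gamma$ be an admissible oval which is not an ellipse, and let $p\ge1$. There are constants $C$ and $q_0$ such that for every $q\ge q_0$ the number of $(p,q)$-orbits is finite and
\begin{equation}\label{lower}
\Delta(p,q)\ge e^{-Cq}.
\end{equation}
\end{theorem}

\noindent The proof occupies \S\S\ref{outline}--\ref{end1}.

\begin{note}
Mart\'in, Ram\'irez-Ros and Tamarit-Sariol \cite{MRT1} proved the upper bound $\Delta(p,q)\le e^{-cq}$ for every oval and all large $q$ prime to $p$. Thus \eqref{lower} is sharp up to the value of $C$.
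\end{note}

\subsection{Classification of admissible ovals with respect to integrability}

\begin{theorem}\label{T2}
For an admissible oval $\gamma$ the following are equivalent.

(i) $\gamma$ is an ellipse.

(ii) A neighborhood of the boundary of the phase cylinder is a union of homotopically nontrivial invariant curves.

(iii) For some $p$, there are $(p,q)$-resonant caustics for infinitely many $q$.
\end{theorem}

\noindent This is deduced from Theorem~\ref{T1} in \S\ref{end2}. Condition (ii) holds if an inner neighborhood of $\gamma$ is foliated by convex caustics, so (ii)$\Rightarrow$(i) is Birkhoff's conjecture for admissible ovals.

\begin{note}
We do not treat nonalgebraic ovals, or the branches excluded in Definition~\ref{adm}, and we do not find the asymptotic behavior of $\Delta(p,q)$. On the other hand, neither Theorem~\ref{T1} nor the implication (iii)$\Rightarrow$(i) is contained in Birkhoff's conjecture, since the caustics in (iii) may form an arbitrarily sparse sequence.
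\end{note}

\subsection{The first order equations attached to a branch}\label{first}

For real $r\ne0,1$ let
\[
G_r(Z)=\frac{Z^r}{r}-\frac{Z^{r-1}}{r-1},\qquad G_r'(Z)=Z^{r-2}(Z-1),
\]
and let $\iota$ be the nontrivial analytic involution near $Z=1$ with $G_r\circ\iota=G_r$. The equations we need are
\begin{equation}\label{model}
Z_{n+1}=\phi(Z_n),\qquad \phi=\sigma\circ\iota,\qquad
\sigma(Z)=\begin{cases}Z/(2Z-1)&\text{(type I, $r>-1$)},\\ 1/Z&\text{(type II, $r>1/2$)}.\end{cases}
\end{equation}
In the variable $V=Z/(1-Z)$ we have $\phi(V)=V+c+O(V^{-2})$, where $c=2(r+1)/3$ for type I and $c=(2r-1)/3$ for type II. The fixed point is parabolic, and \eqref{model} has a formal conserved quantity with two Borel sums $A^\pm(Z)-n$. Here $A^+$ and $A^-$ are the attracting and repelling Fatou coordinates (see the Appendix). Both are defined in two sectors, one on each side of the real axis.

\begin{theorem}\label{T3}
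Assume that \eqref{model} is of type I with $r>0$, $r\ne\frac12,1,2$, or of type II with $r>\frac12$, $r\ne1,2$. Then $A^+-A^-$ is nonconstant in each of the two sectors.
\end{theorem}

\noindent The proof, in \S\ref{S4}, is independent of \S\ref{S3}. The values $r=\frac12$ and $r=2$ are those which occur on conics.

\subsection{Examples}

Theorem~\ref{T1} applies to the oval of any nonsingular real cubic with two components, and to the nonsingular quartic $X^4+Y^4+X^2+Y^2=1$. For small $\epsilon>0$ it applies to $X^2+Y^2/b^2+\epsilon Y^n=1$ with $n=3,4$, which are among the tables studied numerically in \cite{MRT2}; these curves have no singular branches.

It also applies to every oval whose support function is a trigonometric polynomial of degree at least two. Admissibility of these ovals is checked in Note~\ref{trig}.

\section{General remarks on integrable billiards}\label{hist}

The conjecture appears in print in Poritsky's paper \cite{Por}. Lazutkin \cite{Laz} showed that caustics accumulate at the boundary of every sufficiently smooth table of positive curvature. Marvizi and Melrose \cite{MM} showed that $\Delta(p,q)$ decreases faster than any power of $q$.

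Bialy \cite{Bia} proved that only the disk has its whole phase cylinder foliated by homotopically nontrivial invariant curves. Bialy and Mironov \cite{BM2} proved the conjecture for centrally symmetric tables, when the foliation reaches an invariant curve of $4$-periodic orbits. The form of the question involving resonant caustics was studied near ellipses. Avila, De Simoi and Kaloshin \cite{ADK}, for small eccentricity, and Kaloshin and Sorrentino \cite{KS}, in general, showed that a small perturbation of an ellipse with $(1,q)$-resonant caustics for all $q\ge3$ is an ellipse. Perturbative results using only caustics close to the boundary are in \cite{HKS,Kov}. A single resonant caustic gives no rigidity: tables having one are dense \cite{KZ}.

If there is a first integral polynomial in the velocity, the table is an ellipse, by the work of Bialy and Mironov \cite{BM1} and Glutsyuk \cite{Gl1}. Complex inflection points, singular branches and Pl\"ucker's formulas are central to that work, and quasihomogeneous local models of the kind \eqref{model} occur in \cite{Gl2}. There the integral is assumed algebraic. Here the table is algebraic and no integral is assumed to exist.

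The work closest to Theorem~\ref{T1} is \cite{MRT1,MRT2}. In \cite{MRT2} it is conjectured, on numerical evidence, that for generic axisymmetric analytic tables the splitting behaves like $q^{-3}e^{-cq}$ times a constant or oscillating factor. We know of no earlier proof of a lower bound valid for a fixed table and all large $q$.

Reading an exponentially small quantity from a limit equation at a complex singularity is the method of Lazutkin for the standard map, completed by Gelfreich \cite{Gel}, and of Kruskal and Segur \cite{KSe}. The difference $A^+-A^-$ is the invariant of \'Ecalle and Voronin \cite{Eca,Vor}. Its nontriviality for single valued maps goes back to Szekeres and Baker \cite{Bak}, and for the logistic map it is reflected in the barrier of \cite{CK}. The maps \eqref{model} are multivalued, so these results do not apply to them directly.

\section{Proofs}\label{S3}

\subsection{Outline}\label{outline}

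In Lazutkin's parameter $x$, an orbit with many reflections moves horizontally in nearly equal steps. We raise it in the complex $x$ plane until it passes close to the first singularities. At each of them the step receives a kick, which is nonzero by Theorem~\ref{T3}. There may be several singularities at the same height, so we must exclude cancellation between the kicks. We do this by choosing the height so that the return map tends to a composition of shears and exponential polynomial kicks; such a map has no curve of fixed points. A harmonic measure estimate then gives \eqref{lower}.

Throughout, $p$ is fixed, $q$ is large and $h=1/q$.

\subsection{The billiard map in the complex domain}

Let $\psi$ be the direction angle of the tangent to $\gamma$, and $\varrho(\psi)$ the radius of curvature. Lazutkin's parameter is $x=c_0\int\varrho^{1/3}d\psi$. We choose $c_0$ so that $x$ increases by $1$ over $p$ turns.

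Consider a chord of direction $\psi$ whose ends have tangent directions $\psi+\tau_-$ and $\psi+\tau_+$. The component of the chord normal to its own direction is zero, that is,
\begin{equation}\label{chord}
\int_{\tau_-}^{\tau_+}\varrho(\psi+\tau)\sin\tau\,d\tau=0 .
\end{equation}
The billiard map $T$ sends it to the chord with
\begin{equation}\label{refl}
\psi'=\psi+2\tau_+,\qquad \tau_-'=-\tau_+ .
\end{equation}
Both the exchange $\tau_-\leftrightarrow\tau_+$ and the substitution \eqref{refl} preserve the form
\begin{equation}\label{form}
\varrho(\psi+\tau)\sin\tau\;d\tau\wedge d\psi ,
\end{equation}
and therefore so does $T$.

We use two systems of coordinates on short chords. In the \emph{line chart}, $x=x(\psi)$. In the \emph{point chart}, $x$ is the mean of the Lazutkin parameters of the two ends. In both we put $y=x\circ T-x$.

\subsubsection{Exponents of the branches}

Let $\Sigma$ be the compact Riemann surface whose function field is generated by that of $\Gamma$ and by $a=e^{i\psi}$. It is the normalization of $\Gamma$ or a double cover of it. The cubic differential $dx^3$ is meromorphic on $\Sigma$, and $|dx|$ is a flat metric off its zeros and poles.

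A point of $\Sigma$ is of \emph{type I} if $a\ne0,\infty$ there. After a complex rotation we then have $\psi\to0$, and we let $(\xi,\eta)$ be Cartesian coordinates. Otherwise the point is of \emph{type II}. After a reflection we then have $a\to0$, and we let $(\xi,\eta)=(X-iY,X+iY)$, so that $d\eta/d\xi=a^2$. A point at infinity is cyclic exactly when it is of type II.

In both cases, after a translation, the branch has a Puiseux expansion $\eta\sim{\rm const}\cdot\xi^k$. With $\lambda=\nu/\mu$ and $r=k/(k-1)$, the possibilities are:
\[
\begin{array}{l|c|c}
\text{position of the branch}&k&r\\ \hline
\text{at a finite point}&\lambda&\lambda/(\lambda-1)\\
\text{at infinity, not tangent to }\ell_\infty&1-\lambda&(\lambda-1)/\lambda\\
\text{tangent to }\ell_\infty&1-1/\lambda&1-\lambda
\end{array}
\]
The element of arc length is asymptotic to $d\xi$ for type I and equals $a\,d\xi$ for type II. Hence, up to nonzero constant factors,
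\begin{equation}\label{expo}
\varrho\sim\psi^{r-2}\quad\text{(type I)},\qquad \varrho\sim e^{i(2r-1)\psi}\quad\text{(type II)} .
\end{equation}
The point is thus at finite distance for $|dx|$ iff $r>-1$ (type I) or $r>\frac12$ (type II). The borderline values $r=-1$ and $r=\frac12$, respectively, are those at which $dx^3$ has a triple pole.

Let $\Sigma^\circ$ be the set of points at finite distance which lie over ordinary branches. The other points at finite distance will be called \emph{special}. The table gives:

\begin{lemma}\label{Ladm}
If $\gamma$ is admissible, the type and the exponent $r$ of each special point satisfy the assumptions of Theorem~\ref{T3}, and each triple pole of $dx^3$ lies over an ordinary branch.
\end{lemma}

\begin{note}\label{trig}
Let the support function be a trigonometric polynomial of degree $d\ge2$. Then $\Gamma$ is parametrized by $a$. A value $a\ne0,\infty$ at which $\varrho$ vanishes to order $j\ge0$ gives a finite branch with $(\mu,\nu)=(j+1,j+2)$. At $a=0,\infty$ we have $2r-1=-d$, so $r<0$ and the branch is tangent to $\ell_\infty$ at a cyclic point. The oval is therefore admissible.
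\end{note}

\subsubsection{Ordinary branches}

\begin{lemma}\label{Lchart}
Near every point of $\Sigma^\circ$, $x$ is a local parameter, and in at least one of the two charts $T$ is analytic for small $y$ and has the form
\begin{equation}\label{laz}
T(x,y)=(x+y,\;y+O(y^4)).
\end{equation}
At finite points with nonisotropic tangent both charts have this property, and they are related by $\tilde x=x+O(y^2)$, $\tilde y=y+O(y^3)$.
\end{lemma}

\begin{proof}
Take first a finite point with nonisotropic tangent. There $\psi$ is a local parameter and $\varrho$ is analytic and nonzero. Equation \eqref{chord} defines an analytic involution $\tau_-\leftrightarrow\tau_+$, with
\[
\tau_++\tau_-=-\frac{2\varrho'}{3\varrho}\,\tau_+^2+O(\tau_+^3).
\]
In the line chart the second difference of $x$ along an orbit is $x(\psi+2\tau_+)+x(\psi+2\tau_-)-2x(\psi)$. It is invariant under the involution, hence even as a function of $x(\psi+2\tau_+)-x(\psi+2\tau_-)$. Its quadratic term vanishes because $x''/x'=\varrho'/(3\varrho)$. This gives \eqref{laz}.

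Both definitions of $x$ are symmetric in the ends of the chord, and they agree when the ends coincide, so they differ by $O(y^2)$. The first and second differences of this term along orbits are $O(y^3)$ and $O(y^4)$. This proves the assertions about the point chart.

Next take a finite point with isotropic tangent. Then $a$ is a local parameter on $\Sigma$, as is $x$ by \eqref{expo}, and $S=d\eta/d\xi$ is one on $\Gamma$. The slope of the chord with ends $S_1,S_2$ is $\frac12(S_1+S_2)+(S_1-S_2)^2E(S_1,S_2)$, with $E$ analytic. If three consecutive chords have $e^{i\psi}=a_-,a,a_+$, the ends of the middle one are $S_1=aa_-$ and $S_2=aa_+$. Equating its slope to $a^2$ and dividing by $a$, we get
\[
a=\tfrac12(a_-+a_+)+a(a_+-a_-)^2E(aa_-,aa_+).
\]
This determines $a_+$ analytically near the origin, so $T$ is analytic in the line chart.

The remaining points of $\Sigma^\circ$ are noncyclic points at infinity, where $(\xi,\eta)=(1/t,f(t))$ with $f(0)=0\ne f'(0)$. Here $\psi\sim{\rm const}\cdot t^2$ and $r=\frac12$, so $x$ is again a local parameter. The chord with ends $t_1,t_2$ has direction $t_1t_2E(t_1,t_2)$, with $E$ analytic and $E(0,0)\ne0$. The law of reflection at $t$, divided by $t$, reads
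\[
t_-E(t_-,t)+t_+E(t,t_+)=2tE(t,t),
\]
so $T$ is analytic in the point chart. In the last two cases \eqref{laz} follows by continuity from the neighboring points.
\end{proof}

\subsubsection{The nearest singularities}

\begin{lemma}\label{Lstrip}
Let $\gamma$ be admissible and not an ellipse. For some $\rho\in(0,\infty)$, the parametrization of $\gamma$ by $x$ extends to an analytic map $\Pi:\{|\Im x|<\rho\}\to\Sigma^\circ$ with the following property. It extends across the line $\Im x=\rho$, with values in $\Sigma^\circ$, except at a nonempty set of points, finite modulo $1$, at each of which it tends to a special point.
\end{lemma}

\begin{proof}
Let $\rho\le\infty$ be the half-width of the largest strip to which $\Pi$ extends with values in $\Sigma^\circ$. The map $\Pi$ is a periodic local isometry.

If $\rho=\infty$, then $\Pi$ is a covering, since $\CC$ is complete. So $\Sigma^\circ$ is a flat torus or a complete flat cylinder, and $\Sigma\setminus\Sigma^\circ$ is empty or consists of two triple poles of $dx^3$. By Lemma~\ref{Ladm} all branches of $\Gamma$ are ordinary. By \eqref{plucker}, $\Gamma$ is a conic, contrary to the assumption.

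Thus $\rho<\infty$. Being Lipschitz, $\Pi$ extends continuously to the closed strip, with values in the completion of $\Sigma^\circ$, which is obtained by adding the special points. It extends analytically near each boundary point whose image is in $\Sigma^\circ$. Near a boundary point $x_j$ whose image is special, $\Pi$ is the inverse of $x_j+\int dx$, the integral being taken from the special point. Such points $x_j$ are therefore isolated. By periodicity, symmetry in the real axis and maximality of $\rho$, there is at least one on the upper line.
\end{proof}

\subsection{The limit equation at a special point}

In this subsection and the next, one of the points $x_j$ of Lemma~\ref{Lstrip} is placed at $x=0$. We use the line chart and put $w=x/y$.

\begin{lemma}\label{Llimit}
For small $\delta>0$, the maps $T^{\pm1}$ are analytic in
\[
\mathcal D=\{0<|x|<\delta,\ \ |\arg(ix)|<3\pi/4,\ \ |y|<\delta|x|\},
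\]
and they have there the form
\begin{equation}\label{step}
w\mapsto w\pm1+O(w^{-2}),\qquad y\mapsto y\,(1+O(w^{-3})).
\end{equation}
In the variables $w$ and $Y=y/h$, the map $T$ converges locally uniformly, as $h\to0$, to a map
\[
T_0(w,Y)=(\phi_0(w),\,Y B(w)),
\]
where $\phi_0$ is conjugate to the map \eqref{model} of the same type and exponent by a real analytic change of variable. The map $T_0$ preserves a form $b(w)Y^2dw\wedge dY$, where $b\not\equiv0$ is meromorphic at infinity.
\end{lemma}

\begin{proof}
The relations \eqref{expo} come from Puiseux series, so they hold uniformly when $\arg x$ is bounded.

For type I put $\psi=\psi_h\Psi$ and $\tau=\psi_ht$, choosing $\psi_h\to0$ so that $x/h\to X:=\Psi^{(r+1)/3}$. After division by a constant, the integrand of \eqref{chord} tends to $(\Psi+t)^{r-2}t$. Its primitive is $\Psi^rG_r(Z)$, where $Z=1+t/\Psi$. The limits of \eqref{chord} and \eqref{refl} are therefore
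\[
Z_+=\iota(Z_-),\qquad Z_-'=\frac{Z_+}{2Z_+-1},\qquad X'=X\,(2Z_+-1)^{(r+1)/3}.
\]
For type II put $\psi=\psi_h+\Psi$, choosing $\psi_h$ so that $x/h\to X:=e^{i(2r-1)\Psi/3}$. The normalized integrand tends to $X^3e^{i(2r-1)\tau}\sin\tau$. Its primitive is $-\frac14X^3G_r(Z)$, where $Z=e^{2i\tau}$. The limit equations are
\[
Z_+=\iota(Z_-),\qquad Z_-'=1/Z_+,\qquad X'=X\,Z_+^{(2r-1)/3}.
\]
In both cases $X'/X=1+1/w$, so $1/w$ is an invertible real analytic function of $Z_--1$. The limit of \eqref{form}, suitably normalized, is invariant and homogeneous of degree $3$ in $X$. This proves the assertions about $T_0$.

The primitives have a nondegenerate critical point at $Z=1$. Hence the rescaled maps and their inverses are analytic and converge uniformly for $X$ in a compact annular sector and $Y$ in a fixed disk about $0$. By Lemma~\ref{Lchart}, each of them changes $Y$ by a function vanishing to order four at $Y=0$. Schwarz's lemma gives a uniform bound $O(Y^4)$. Applying it with $h=|x|$, we find that $y$ changes by $O(y^4/x^3)$, which implies \eqref{step}.
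\end{proof}

\subsection{Passage below a special point}

Let $N=\lfloor\delta q/10\rfloor$. To an orbit segment $(w_n,y_n)$, $|n|\le N$, we attach its incoming and outgoing data
\[
z^\pm=w_{\pm N}\mp N,\qquad Y^\pm=y_{\pm N}/h .
\]

\begin{lemma}\label{Lpass}
Let $R$ be a sufficiently large constant, and let $q$ be large.

(i) For $|\Re z|\le3$, $R-1\le-\Im z\le q^{2/3}+1$ and $|Y-1|\le\frac18$, there is an orbit segment in $\mathcal D$, analytic in $(z,Y)$, with $(z^-,Y^-)=(z,Y)$. It satisfies
\[
z^+=z+O(z^{-1}),\qquad Y^+=Y\,(1+\kappa_q(z,Y)),\qquad \kappa_q=O(z^{-2}).
\]

(ii) There is a series $F_q(\xi)=\sum_{k\ge1}c_{k,q}\xi^k$, with $|c_{k,q}|\le1$, such that
\begin{equation}\label{kick}
\kappa_q(z,Y)=F_q\big(e^{-2\pi i(z+iR)}\big)+O\big(h^{4/3}+h|z|^{-2}\big)
\end{equation}
for $|\Re z|\le1$, $R+1\le-\Im z\le q^{2/3}-1$ and $|Y-1|\le h$.

(iii) Each $c_{k,q}$ has a limit as $q\to\infty$, and the limits are not all zero.
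\end{lemma}

\begin{proof}
(i) Start from $(w,y)$ with $|\Re w|\le4$, $R/2\le-\Im w\le2q^{2/3}$ and $|y/h-1|\le\frac14$. Since $\sum_{n\in\mathbb Z}|w+n|^{-l}=O(|w|^{1-l})$ for $l=2,3$, induction with \eqref{step} gives
\begin{equation}\label{orbit}
w_n=w+n+O(w^{-1}),\qquad y_n=y\,(1+O(w^{-2})),\qquad |n|\le N+1 .
\end{equation}
The orbit stays in $\mathcal D$, because $\Im w_n<-R/4$, $|\arg y_n|<\pi/4$ and $|w_ny_n|<\delta$. The analytic maps $(w,y/h)\mapsto(z^\pm,Y^\pm)$ are within $O(1/R)$ of the identity. The incoming one therefore has an analytic inverse on the smaller region in (i), and the estimates follow from \eqref{orbit}.

(ii) Let $f(z)=\kappa_q(z,1)$. By Cauchy's inequality, $\kappa_q(z,Y)-f(z)=O(h|z|^{-2})$ for $|Y-1|\le h$. Shifting an orbit segment by one step changes $z^-$ by $1+O(h^2)$ and $Y^\pm$ by $O(h^3)$, since $|w_{\pm N}|$ is of order $q$. It follows that
\begin{equation}\label{almost}
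f(z+1)-f(z)=O(h^2)\qquad(-2\le\Re z\le1,\ \ R\le-\Im z\le q^{2/3}).
\end{equation}
For $z$ as in (ii), the residue theorem gives
\[
f(z)=\oint\frac{f(\zeta)\,d\zeta}{1-e^{-2\pi i(\zeta-z)}},
\]
where the contour bounds the rectangle $|\Re(\zeta-z)|\le\frac12$, $R\le-\Im\zeta\le q^{2/3}$. On the vertical sides the kernel takes equal values, of modulus at most $1$. By \eqref{almost} these sides contribute $O(q^{2/3}h^2)=O(h^{4/3})$. The bottom side contributes $O(h^{4/3})$, because $f=O(\zeta^{-2})$. Expanding the kernel on the top side, we obtain
\[
\sum_{k\ge1}e^{-2\pi ik(z+iR)}\int_{\Re z-1/2}^{\Re z+1/2}f(t-iR)e^{2\pi ikt}dt .
\]
By \eqref{almost}, the integral is within $O(h^2)$, uniformly in $k$, of
\[
c_{k,q}:=\int_{-1/2}^{1/2}f(t-iR)e^{2\pi ikt}dt .
\]
This proves \eqref{kick}. Also $|c_{k,q}|\le1$ if $R$ is large.

(iii) Write $T_0^n(w,Y)=(\phi_0^n(w),YB_n(w))$. By \eqref{step} the limits
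\[
A^\pm(w)=\lim_{n\to\pm\infty}(\phi_0^n(w)-n),\qquad B^\pm(w)=\lim_{n\to\pm\infty}B_n(w)
\]
exist. The tails of the sums leading to \eqref{orbit} are small uniformly in $q$, and each fixed iterate of $T$ converges to that of $T_0$. Hence $(z^\pm,Y^\pm)\to(A^\pm(w),YB^\pm(w))$, and $f$ converges locally uniformly to
\[
f_0(z)=\frac{B^+(w)}{B^-(w)}-1,\qquad z=A^-(w).
\]
This function has period $1$ and tends to zero as $\Im z\to-\infty$. The $c_{k,q}$ converge to its Fourier coefficients, so it remains to show that $f_0\not\equiv0$.

Invariance of the form in Lemma~\ref{Llimit} means that
\[
b(w)=b(\phi_0^n(w))\,B_n(w)^3\,(\phi_0^n)'(w).
\]
Letting $n\to\pm\infty$, we see that $b(\infty)\ne0,\infty$ and that $b=b(\infty)(B^\pm)^3(A^\pm)'$. If $f_0\equiv0$, then $B^+=B^-$, and so $A^+-A^-$ is constant in the lower sector. By Lemma~\ref{Ladm}, this contradicts Theorem~\ref{T3}.
\end{proof}

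\subsection{The return map}

We go back to the global parameter $x$. Choose a short closed interval $I\subset\RR$, with center $x_*$, such that $\Pi$ maps $I+i[0,\rho]$ to finite points of $\Sigma^\circ$ with nonisotropic tangent. Let $x_1,\dots,x_m$ be the points of Lemma~\ref{Lstrip} with
\[
x_*<\Re x_1<\dots<\Re x_m<x_*+1 .
\]
We take $\delta$ small compared with the distances between $I$, the $\Re x_j$ and $I+1$, and use the same $\delta$ and $R$ for all $j$. Lemma~\ref{Lpass} gives series $F_{j,q}$, with coefficients $c_{j,k,q}$.

\subsubsection{Choice of the height}

Define
\[
t_q=\min_{j,k}\big(q|c_{j,k,q}|\big)^{-1/k},\qquad P_{j,q}(\xi)=qF_{j,q}(t_q\xi).
\]
By Lemma~\ref{Lpass}(iii), some $|c_{j,k_0,q}|$, with $k_0$ fixed, is bounded away from zero. Together with $|c_{j,k,q}|\le1$, this shows that the minimum is attained and that
\[
q^{-1}\le t_q\le{\rm const}\cdot q^{-1/k_0}.
\]
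All coefficients of the $P_{j,q}$ have modulus at most $1$, and one of them has modulus $1$. Those of degree $k>k_0$ are $O(t_q^{k-k_0})$. Consequently:

\begin{lemma}\label{Lpoly}
Every sequence $q\to\infty$ has a subsequence along which the $P_{j,q}$ converge, locally uniformly in the unit disk, to polynomials without constant term which are not all zero.
\end{lemma}

Put $\epsilon=1/100$. Fix $L>1$, independent of $q$, such that $\sum_j|P_{j,q}(\xi_j)|\le\epsilon/4$ whenever all $|\xi_j|\le e^{-2\pi(L-1)}$. Let
\[
\rho_q=\rho-h\Big(R+L+\frac1{2\pi}\ln\frac1{t_q}\Big),\qquad \mathcal R_q=I+i[0,\rho_q].
\]
Then $q(\rho-\rho_q)$ tends to infinity and is $O(\ln q)$.

\subsubsection{Shears and kicks}

To the $n$-th chord $(x,y)$ of an orbit we attach the scaled variables
\[
u=qx-n,\qquad v=q(qy-1).
\]
By Lemma~\ref{Lchart}, a change of chart alters $u$ and $v$ by $O(h)$. At the times $n=0$ and $n=q$ we describe the chord whose ends have parameters $s,s'$ by
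\begin{equation}\label{base}
(x,y)=(s+h/2,\ s'-s).
\end{equation}
This too differs from the point chart by $O(h)$ in $u$ and $v$.

\begin{lemma}\label{Lreturn}
For initial data $x\in\mathcal R_q$, $|v|\le\epsilon$, the iterate $T^q$ is analytic. In the variables $(u,v)$ it differs by $o(1)$, uniformly as $q\to\infty$, from
\begin{equation}\label{Mq}
M_q=D_m\circ K_m\circ D_{m-1}\circ\dots\circ D_1\circ K_1\circ D_0,
\end{equation}
where
\[
D_j(u,v)=(u+l_jv,\ v),\qquad K_j(u,v)=\Big(u,\ v+qF_{j,q}\big(e^{-2\pi i(u-qx_j+iR)}\big)\Big),
\]
and $l_0,\dots,l_m$ are the lengths into which the $\Re x_j$ divide the interval $[\Re x,\Re x+1]$. The kicks in \eqref{Mq} have total modulus at most $\epsilon/4$.
\end{lemma}

\begin{proof}
If $\Im u\le q\rho_q+1$, the argument of $F_{j,q}$ has modulus at most $t_qe^{-2\pi(L-1)}$. Hence, along \eqref{Mq}, the kicks have total modulus at most $\epsilon/4$, $|v|$ stays below $2\epsilon$, and $u$ moves by less than $2\epsilon$. By Cauchy's inequality, the factors of \eqref{Mq} are uniformly Lipschitz near these points. We follow the true orbit by induction, under the same bounds.

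One step of $T$ adds $hv$ to $u$. At a fixed distance from the $x_j$ it adds $O(h^2)$ to $v$, by \eqref{laz} and compactness, and only a bounded number of changes of chart is needed. Over such a stretch the orbit follows the shear with error $O(h)$.

Let $d=q(\rho-\Im x)$, where $x$ is the initial point, and let $n_j$ be the integer nearest to $q\Re(x_j-x)$. It remains to consider the times $|n-n_j|\le N$.

Suppose $d\ge q^{2/3}/2$. By \eqref{step} the total change of $v$ is at most
\[
{\rm const}\cdot q\sum_n(d+|n-n_j|)^{-3}=O(q/d^2)=o(1).
\]
The kick in $K_j$ is also $o(1)$, and the claim follows.

Suppose $d<q^{2/3}/2$, and let $(u,v)$ be the values at time $n_j-N$. With $\zeta=u+n_j-qx_j$, the incoming data are
\[
Y^-=1+hv,\qquad z^-=\frac{\zeta-N}{1+hv}+N=\zeta+Nhv+o(1).
\]
They lie in the range of Lemma~\ref{Lpass}(ii), and $|z^-|\ge d-1\to\infty$. Thus $z^+=z^-+o(1)$, and $Y^+=1+hv^+$ with
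\[
v^+=v+qF_{j,q}\big(e^{-2\pi i(z^-+iR)}\big)+o(1).
\]
At time $n_j+N$ the position is $x_j+hY^+(z^++N)$, so the value of $u$ has become
\[
u+Nhv+Nhv^++o(1).
\]
Since $n_j$ is an integer, this is a shear of length $Nh$, followed by $K_j$ and by another shear of length $Nh$. Joining the stretches gives \eqref{Mq}.
\end{proof}

\subsubsection{The kicks cannot cancel}

\begin{lemma}\label{Lax}
Let $M$ be a composition as in \eqref{Mq}, with constants $l_j>0$ and kicks
\[
K_j(u,v)=\big(u,\ v+P_j(e^{-2\pi iu})\big),
\]
where the $P_j$ are polynomials without constant term, not all zero. There is no function $v(u)$, analytic in a disk, such that all the points $(u,v(u))$ are fixed by $M$.
\end{lemma}

\begin{proof}
Suppose there is one, and let $u_j(u)$ be the first coordinate at the $j$-th kick. Discard the indices with $P_j=0$. The orbit is closed, so the value of $v$ between two cyclically consecutive kicks is the difference of the corresponding $u_j$, divided by a positive constant. Each $P_j(e^{-2\pi iu_j})$, being a jump of $v$, is thus a linear combination of the $u_i$. It follows that all the $e^{-2\pi iu_j}$ are algebraic over the field $\mathcal K$ generated over $\CC$ by the $u_i$.

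Let $n$ be the dimension of the $\mathbb Q$-span of the $u_i$ modulo constants. Then $n\ge1$, because $u$ itself is a linear combination of the $u_i$. The field $\mathcal K$ has transcendence degree at most $n$, and adjoining the exponentials does not increase it. This contradicts Theorem~\ref{Ax}.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{T1}}\label{end1}

\subsubsection{The obstruction}

By Lemma~\ref{Lreturn}, the change of $u$ under $T^q$ differs from the initial value of $v$ by at most $\epsilon/4+o(1)$. By Rouch\'e's theorem, for each $x\in\mathcal R_q$ there is exactly one $v=v_q(x)$ in $|v|<\epsilon$ for which $u$ returns to its initial value, and $v_q$ is analytic. Let $E_q(x)$ be the change of $v$ along this orbit. Then $E_q$ is analytic and $|E_q|\le1$. By \eqref{laz}, the same construction works throughout a fixed horizontal strip around $\RR$, and $v_q$ is real on $\RR$.

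Let $U_q$ be the closed disk with center $x_*+i(\rho_q-h)$ and radius $h/2$. We claim that
\begin{equation}\label{top}
\liminf_{q\to\infty}\ \max_{U_q}|E_q|>0 .
\end{equation}
Translate $u$ by $q(x_*+i\rho_q)$, so that $U_q$ becomes the disk $|u+i|\le\frac12$. The kicks become
\[
P_{j,q}\big(\omega_{j,q}e^{-2\pi L}e^{-2\pi iu}\big),\qquad |\omega_{j,q}|=1 .
\]
If \eqref{top} fails, take a sequence along which $E_q\to0$ on this disk. By Lemma~\ref{Lpoly} and Montel's theorem we may assume that the $P_{j,q}$, the $\omega_{j,q}$ and the $v_q$ converge. Then $T^q$ converges to a map $M$ as in Lemma~\ref{Lax}, and the graph of $\lim v_q$ consists of fixed points of $M$. This is impossible, and \eqref{top} follows.

\subsubsection{Return to the real axis}

With $\alpha=\pi/|I|$, the function
\[
H(x)=\cos\big(\alpha(\Re x-x_*)\big)\,\frac{\sinh\big(\alpha(\rho_q-\Im x)\big)}{\sinh(\alpha\rho_q)}
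\]
is harmonic in $\mathcal R_q$. It lies between $0$ and $1$ on $I$ and vanishes on the other three sides. The maximum principle gives
\[
\ln|E_q(x)|\le H(x)\,\ln\max_I|E_q| .
\]
On $U_q$ we have $H\ge{\rm const}\cdot h$. Hence \eqref{top} implies
\begin{equation}\label{realE}
\max_I|E_q|\ge e^{-C_1q}
\end{equation}
for some $C_1$ and all large $q$.

\subsubsection{Lengths}\label{lengths}

For real $x$, the orbit with $v=v_q(x)$ is, by \eqref{base}, a loop: it leaves a point of $\gamma$ and returns to it after $q$ chords and $p$ turns. Let $\mathcal L_q(x)$ be its length; this is the loop function of \cite{MM}. It is real analytic and periodic. Its derivative with respect to arc length is $\cos\theta_q-\cos\theta_0$, where $\theta_0$ and $\theta_q$ are the angles with the tangent at departure and at return. The angle is an analytic function of $(s,y)$ with a simple zero at $y=0$, and $y$ changes along the loop by $h^2E_q$. Hence $|\mathcal L_q'|$ lies between two positive constant multiples of $h^3|E_q|$, and the critical points of $\mathcal L_q$ give $(p,q)$-orbits.

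For large $q$, every $(p,q)$-orbit arises in this way. Indeed, its steps $s'-s$ are positive and add up to $1$, so one of them is at most $h$. By \eqref{laz} all of them are then at most $2h$, and therefore equal to $h+O(h^3)$. Thus $v=O(h)$, and $v=v_q(x)$ by uniqueness. Consequently
\[
\Delta(p,q)=\max\mathcal L_q-\min\mathcal L_q .
\]
By \eqref{realE}, $\mathcal L_q$ is not constant. It has finitely many critical points in a period, so there are finitely many $(p,q)$-orbits.

Finally, $\mathcal L_q'$ is analytic and uniformly bounded in a fixed strip, so $\mathcal L_q''$ is uniformly bounded on $\RR$. Landau's inequality gives
\[
\max|\mathcal L_q'|^2\le4\,\Delta(p,q)\,\max|\mathcal L_q''| .
\]
With \eqref{realE} we obtain $\Delta(p,q)\ge{\rm const}\cdot q^{-6}e^{-2C_1q}$, which implies \eqref{lower}. \qed

\subsection{Proof of Theorem~\ref{T2}}\label{end2}

Ellipses satisfy (ii) and (iii), the caustics being confocal ellipses. A $(p,q)$-resonant caustic gives infinitely many $(p,q)$-orbits, so (iii) implies (i) by Theorem~\ref{T1}.

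Assume (ii). By \S\ref{lengths}, for large $q$ every $(1,q)$-orbit is close to the boundary of the phase cylinder, and so lies on an invariant curve. By Theorem~\ref{twist} all these orbits have the same length. Thus $\Delta(1,q)=0$, and (i) follows from Theorem~\ref{T1}. \qed

\section{Singularities of the conserved quantity: proof of Theorem~\ref{T3}}\label{S4}

\subsection{A consequence of single valuedness}

The involutions $\iota$ and $\sigma$ are real. Hence $J(Z)=\overline{\iota(Z)}$ and $S(Z)=\overline{\sigma(Z)}$ are anticonformal reflections, and $\phi=S\circ J$. Their fixed curves cross the real axis at right angles at $Z=1$.

Suppose, contrary to the theorem, that $A^+-A^-$ is constant in one of the two sectors. By symmetry it is constant in both. Since $J$ conjugates $\phi$ to $\phi^{-1}$, the function $-\overline{A^+\circ J}$ is a repelling Fatou coordinate, and so equals $A^-$ up to a constant. The same applies to $S$. Therefore
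\begin{equation}\label{straight}
\Re A^+\ \text{is constant on the fixed curves of $J$ and of $S$, in each sector.}
\end{equation}
We shall continue $A^+$ along one of these curves by the equation $A^+=A^+\circ\phi-1$, and reach a point where \eqref{straight} is impossible.

\subsection{The case $r>1$: a corner}\label{corner}

In the variable $V=Z/(1-Z)$ we have $S(V)=-\beta-\overline V$, where $\beta=0$ for type I and $\beta=1$ for type II. The function $G_r$ is a constant multiple of $e^g$, with
\begin{equation}\label{gV}
g(V)=(r-1)\ln V+\ln(V+r)-r\ln(V+1),\qquad g'(V)=\frac{r(r-1)}{V(V+1)(V+r)} .
\end{equation}
This is the Schwarz--Christoffel map of the upper half plane onto the strip $-\pi<\Im g<\pi(r-1)$, slit along the negative real axis. The reflection $J$ corresponds to $g\mapsto\overline g$. Its fixed curve $\Lambda=g^{-1}((0,\infty))$ runs from infinity to $-1$, where it arrives with
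\begin{equation}\label{foot}
\arg(V+1)\to\pi(r-1)/r .
\end{equation}
Let $D$ be the part of the upper half plane where $0<\Im g<\pi$. Then $J$ is defined and injective on $D\cup\Lambda$, and maps it into $\{\Im g\le0\}$.

\begin{lemma}\label{Linv}
$\phi(D\cup\Lambda)\subset D$.
\end{lemma}

\begin{proof}
Let $\theta_1$ and $\theta_2$ be the angles subtended at $V$ by $[-1,0]$ and $[-r,-1]$:
\[
\theta_1=\int_0^1\frac{\Im V\,dt}{|V+t|^2},\qquad \theta_2=\int_1^r\frac{\Im V\,dt}{|V+t|^2},\qquad \Im g=(r-1)\theta_1-\theta_2 .
\]
If $\Re V\ge-\frac12$, every value of the integrand on $[0,1]$ exceeds every value on $(1,r]$, so $\Im g>0$.

Now let $\Im g(V)\le0$. Then $\Re V<-\frac12$, so $\Re S(V)>-\frac12$ and $\Im g(S(V))>0$. Also $\theta_1(S(V))\le\theta_1(V)$, with equality when $\beta=1$. Hence
\[
\Im g(S(V))<(r-1)\theta_1(V)\le\theta_2(V)<\pi .
\]
Thus $S$ maps $\{\Im g\le0\}$ into $D$.
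\end{proof}

On the real axis, $\iota$ maps $(0,\infty)$ onto $(-\infty,-r)$, so $\phi$ maps $(0,\infty)$ onto $(r-\beta,\infty)$. By reflection, $\phi$ is a univalent self-map of the domain $\Omega$ formed by $D$, its mirror image and $(0,\infty)$. By Lemma~\ref{Lcont}, $A^+$ extends univalently to $\Omega$, with real nonzero derivative on $(0,\infty)$.

By \eqref{straight} and analyticity, $\Re A^+$ is constant on all of $\phi(\Lambda)=S(\Lambda)$, and hence on $\phi^2(\Lambda)$. If either curve ends at a point of $(0,\infty)$, it must therefore arrive at a right angle. By \eqref{foot}, $S(\Lambda)$ ends at $1-\beta$, at the angle $\pi/r$ with the positive direction.

For type I the endpoint is $1$, so $r=2$.

For type II the endpoint is $0$. As $V\to0$ in $D$, \eqref{gV} gives $\phi(V)-(r-1)\sim cV^{r-1}$ with $c>0$. So $\phi^2(\Lambda)$ ends at $r-1>0$, at the angle $\pi(r-1)/r$, and again $r=2$.

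In both cases this contradicts the assumption on $r$.

\subsection{Type I with $0<r<1$}

The substitution $V\mapsto rV$ commutes with $\sigma(V)=-V$. By the formula for $g'$ in \eqref{gV}, it conjugates the involution $\iota$ of exponent $r$ to that of exponent $1/r$. Since $r\ne\frac12$, \S\ref{corner} applies.

\subsection{Type II with $\frac12<r<1$: a cusp}

Let $b=1-r$, so that $0<b<r$, and use the variable $\zeta=\ln Z$. Then $S(\zeta)=-\overline\zeta$, and $G_r$ is a constant multiple of $e^g$, where now
\begin{equation}\label{gz}
g(\zeta)=\ln(r+be^\zeta)-b\zeta=\frac{br}2\,\zeta^2+\frac{br(r-b)}6\,\zeta^3+O(\zeta^4).
\end{equation}
This is the Schwarz--Christoffel map of the strip $0<\Im\zeta<\pi$ onto the strip $-\pi b<\Im g<\pi r$, slit along the positive real axis. The point $\ln(r/b)+i\pi$ divides the line $\Im\zeta=\pi$ into a left half, where $\Im g=-\pi b$, and a right half, where $\Im g=\pi r$.

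Reflect the part $\{\Im g<0\}$ in the left half line, and the part $\{\Im g>0\}$ in the right one. We obtain disjoint subdomains $\Omega$ and $\Omega'$ of the strip $0<\Im\zeta<2\pi$, and conformal maps, both continuing $g$,
\[
g_1:\Omega\to\{-2\pi b<\Im g<0\},\qquad g_2:\Omega'\to\{0<\Im g<2\pi r\}.
\]

The domain $\Omega$ contains the half strip $\{\Re\zeta\le0,\ 0<\Im\zeta<2\pi\}$. Indeed, for $0<t\le1$ and $0<\theta<\pi$,
\[
\arg(r+bte^{i\theta})\le\arg(r+be^{i\theta})=\int_0^\theta\Re\frac{be^{is}}{r+be^{is}}\,ds<b\theta ,
\]
because, as $b<r$, the integrand attains its maximum $b$ only at $s=0$. It follows that $\Omega'$ lies in $\Re\zeta>0$, and that $S(\Omega')\subset\Omega$.

Since $b<r$, the reflection $J=g_2^{-1}\circ\overline{g_1}$ is defined on all of $\Omega$. Thus $\phi=S\circ J$ is a univalent self-map of $\Omega$. The attracting direction at $0$ is the negative one, so by Lemma~\ref{Lcont} $A^+$ extends univalently to $\Omega$. By \eqref{straight}, $\Re A^+$ is constant on the segment from $0$ to $2\pi i$.

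Near the end of this segment, $g_1(2\pi i+\zeta)=g(\zeta)-2\pi ib$. The conjugate value $2\pi ib$ is an interior point of the range of $g_2$. Therefore $A^+=A^+\circ\phi-1$ extends to a neighborhood of $2\pi i$, in the form
\[
A^+(2\pi i+\zeta)=W(g(\zeta)),
\]
where $W$ is analytic at $0$ and $W'(0)\ne0$. The real analytic function $\Re W(g(it))$ of $t$ is constant. By \eqref{gz}, the vanishing of its $t^2$ coefficient gives $\Re W'(0)=0$. Since $r\ne b$, the vanishing of its $t^3$ coefficient gives $\Im W'(0)=0$. This contradiction completes the proof of Theorem~\ref{T3}. \qed

\appendix
\section{Appendix: parabolic fixed points}

We recall some standard facts; see \cite[\S10]{Mil}. Let $\phi(w)=w+1+O(w^{-2})$ be analytic near infinity. For any $\alpha<\pi$, the Fatou coordinates
\[
A^\pm(w)=\lim_{n\to\pm\infty}\big(\phi^n(w)-n\big)
\]
exist and are univalent for $|\arg(\pm w)|<\alpha$ and $|w|$ large. They satisfy $A^\pm\circ\phi=A^\pm+1$ and $A^\pm(w)=w+O(1/w)$. Any analytic solution of the same equation in such a sector which is asymptotic to $w$ differs from $A^\pm$ by a constant. Every forward orbit tending to infinity eventually enters the sector of $A^+$. The two functions are the Borel sums of one formal series \cite{Eca}; the proofs above use only their description as limits.

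The following continuation principle is the one applied in \cite{CK} to the Leau domain of the logistic map.

\begin{lemma}\label{Lcont}
Let $\Omega$ be a hyperbolic domain with the parabolic point on its boundary. Let $\phi$ be a univalent self-map of $\Omega$ which agrees with the parabolic germ near that point. Assume that the orbits of the points of some nonempty open subset of $\Omega$ tend to the parabolic point. Then $A^+$ extends to a univalent function on $\Omega$.
\end{lemma}

\begin{proof}
By the theorems of Montel and Vitali, $\phi^n$ tends to the parabolic point locally uniformly in $\Omega$. On each compact set, $A^+\circ\phi^n-n$ is then defined, injective and independent of $n$ for large $n$.
\end{proof}

\subsection{Other results used in the proofs}

\begin{theorem}[Pl\"ucker; {\cite[Ch.~2, \S4]{GH}}]
For an irreducible plane curve of degree $d\ge2$ and geometric genus $g$,
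\begin{equation}\label{plucker}
\sum_{\rm branches}(\mu+\nu-3)=3(d+2g-2).
\end{equation}
\end{theorem}

\begin{theorem}[Ax \cite{Ax}]\label{Ax}
Let $f_1,\dots,f_n$, $n\ge1$, be analytic in a disk and linearly independent over $\mathbb Q$ modulo constants. Then $\CC(f_1,\dots,f_n,e^{f_1},\dots,e^{f_n})$ has transcendence degree at least $n+1$ over $\CC$.
\end{theorem}

\begin{theorem}[see \cite{MF,Sib}]\label{twist}
Every orbit on a homotopically nontrivial invariant curve of an exact area preserving twist map is action minimizing. In particular, a $(1,q)$-orbit of a convex billiard which lies on such a curve has the greatest length among all $(1,q)$-orbits.
\end{theorem}

\end{document}
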